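\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On the periodic and homoclinic points of the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_k$ be the Chirikov standard map of the torus. We prove that, for all but countably many parameters $k$, every periodic point of $F_k$ is hyperbolic or irrationally elliptic and every homoclinic intersection is transverse. Thus the Kupka--Smale theorem for periodic and homoclinic orbits holds inside this one-parameter family. In particular, for the same parameters every hyperbolic periodic point has transverse homoclinic points on all four of its branches. We also prove that $F_k$ has the Artin--Mazur property for every $k\neq0$: the number of its periodic points grows at most exponentially with the period.
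\end{abstract}
\maketitle

\section{Introduction}

Much of the theory of smooth dynamical systems starts from the theorem of Kupka and Smale \cite{Kupka,Smale}: for a generic diffeomorphism all periodic points are hyperbolic, and their stable and unstable manifolds are transverse. Robinson \cite{Robinson} proved the conservative version, in which irrationally elliptic points must be allowed, and Broer and Tangerman \cite{BroerTangerman} treated real-analytic systems. For area-preserving maps of surfaces these properties are the starting point for proving Poincar\'e's prediction that, generically, every hyperbolic periodic point has a homoclinic point. This was done by Pixton on the sphere \cite{Pixton}, by Oliveira on the torus \cite{Oliveira1987}, and by Le Calvez and Sambarino in higher genus \cite{LS}.

A second classical question concerns the number of periodic points. Artin and Mazur \cite{AM} showed that, for a dense set of smooth maps, the number of isolated points of period $n$ grows at most exponentially. Arnold \cite{Arnold} asked whether this holds for typical maps and for analytic ones. Kaloshin \cite{Kaloshin} and Berger \cite{Berger} found that faster growth is abundant in the smooth setting. Asaoka \cite{Asaoka} used KAM circles to show that arbitrarily fast growth is dense in an open set of real-analytic Hamiltonian diffeomorphisms of the torus.

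All of these results rely on perturbations in an infinite-dimensional space, and they give no information about a prescribed family of maps. For polynomial automorphisms of $\C^2$ of a fixed degree the exponential bound follows from B\'ezout's theorem, and the Kupka--Smale theorem was proved by Buzzard, Hruska and Ilyashenko \cite{BHI} by analytic continuation in the full parameter space.

The basic example in conservative dynamics is neither polynomial nor equipped with spare parameters. It is the standard family \cite{Chirikov}, which in suitable coordinates on $\T^2=(\R/2\pi\Z)^2$ reads
\begin{equation}\label{eq:standard}
 F_k(z,w)=(2z-w+kg(z),\,z),\qquad k\in\R,
\end{equation}
with $g(z)=\sin z$. Gelfreich \cite{Gelfreich}, completing the work of Lazutkin, proved that the primary homoclinic orbits of the hyperbolic fixed point are transverse for small $k\ne0$; see \cite{BGM} for more general $g$. For large $k$, Aubry and Abramovici \cite{AA} constructed many hyperbolic orbits by continuation from the \emph{anti-integrable limit} $k=\infty$. On the other hand, Duarte \cite{Duarte} showed that homoclinic tangencies and elliptic islands occur for a dense set of large parameters; see also \cite{Gorodetski}. These results concern particular orbits. To our knowledge, it was not known whether there is even one parameter for which all periodic points are nondegenerate, or one for which all homoclinic points are transverse.

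One reason to ask is the following theorem of Oliveira and Contreras \cite[Corollary~4.9]{OC}. A periodic point is \emph{irrationally elliptic} if its multipliers have modulus one and are not roots of unity. The \emph{branches} of a hyperbolic periodic point $p$ are the components of $W^s(p)\setminus\{p\}$ and $W^u(p)\setminus\{p\}$. A \emph{connection} is a stable branch which is also an unstable branch, possibly of another periodic point.

\begin{theorem}[Oliveira--Contreras]\label{thm:oc}
Let $F$ be an orientation- and area-preserving diffeomorphism of $\T^2$. Suppose that all periodic points of $F$ are hyperbolic or irrationally elliptic and that $F$ has no connections. Then each of the four branches of every hyperbolic periodic point contains a homoclinic point.
\end{theorem}

For the standard map they could use only a version of this theorem for fixed points, whose multipliers can be computed by hand. It gives homoclinic points of the fixed point $(0,0)$ for all $k>0$, $k\ne4$; see \cite{OC,Oliveira2024}.
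\medskip

Throughout the paper $g$ is any non-constant real trigonometric polynomial whose zeros in $\C$ are simple, for example $g=\sin$, and $F_k$ is given by \eqref{eq:standard}. Our main theorem treats all periods at once.

\begin{theorem}\label{thm:main}
There is a countable set $E\subset\R$ such that the following hold for every $k\in\R\setminus E$.
\begin{enumerate}
\item Every periodic point of $F_k$ is hyperbolic or irrationally elliptic.
\item For every hyperbolic periodic orbit $O$ of $F_k$, the manifolds $W^s(O)$ and $W^u(O)$ are transverse at all points of their intersection.
\item Each of the four branches of every hyperbolic periodic point contains a transverse homoclinic point.
\end{enumerate}
Moreover, for Lebesgue almost every $k$, all elliptic periodic points of $F_k$ are Lyapunov stable.
\end{theorem}

The set $E$ cannot be taken discrete, or even nowhere dense. For $g=\sin$, statement (1) fails on a dense subset of $(0,4)$ because of the elliptic fixed point, and statement (2) fails for a dense set of large $k$ by \cite{Duarte}. The full Kupka--Smale property also asks for transversality of $W^u(O)$ and $W^s(O')$ for two different orbits. We obtain this only under an additional hypothesis, see Remark~\ref{rem:hetero}, and we leave the general heteroclinic case open.

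For the growth of the number of periodic points, the integrable case $k=0$ is the only exception.

\begin{theorem}\label{thm:count}
For every real $k\neq0$ there is a constant $C$ such that
$$
 \#\Fix(F_k^n)\le C^n\qquad\text{for all } n\ge1 .
$$
\end{theorem}

For smooth surface diffeomorphisms, exponential bounds are known for the periodic points whose Lyapunov exponents stay away from zero, by the work of Burguet \cite{Burguet} and of Liao and Tong \cite{LT}. For the standard map, Khovanskii's theory \cite{Khovanskii} bounds the number of nondegenerate points of period $n$ by $2^{O(n^2)}$. Theorem~\ref{thm:count} counts all periodic points. It includes the small parameters, for which $F_k$ has KAM circles, the source of fast growth in \cite{Asaoka}.

The proofs grew out of an idea of Boc Thaler \cite{BT}. He writes a holomorphic curve of periodic points of a composition of transcendental H\'enon maps as a cyclic system $f_j(x_j)=x_{j+1}+\delta_jx_{j-1}$. Although $f_j(x_j)$ need not be larger than $x_j$ pointwise, it is much larger on average, as measured by the Nevanlinna characteristic, and the linear right-hand side cannot keep up. We make the same comparison with the mean square in place of the characteristic, using the pluriharmonic function $\re\sum x_j^2$. In this form it does not depend on the conformal type of the curve, it is uniform in the period, and it applies to infinite orbits. The plan of excluding a persistent degeneracy by continuing it to a region of parameters where it is impossible is that of \cite{BHI}.
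\medskip

{\it Organization of the paper:} Section~\ref{sec:periodic} presents the method for periodic orbits, where there are only finitely many variables, and proves part (1) of Theorem~\ref{thm:main}. Section~\ref{sec:stable} contains what we need about complex stable manifolds. Parts (2) and (3) are proved in Section~\ref{sec:homoclinic}, and Theorem~\ref{thm:count} in Section~\ref{sec:count}.

\section{Exclusion of constant multipliers}\label{sec:periodic}

An orbit of $F_k$ is a sequence of points of the form $(x_j,x_{j-1})$. If we lift each $x_j$ to $\R$ in any way, then
\begin{equation}\label{eq:orbit}
 (\Delta x)_j-kg(x_j)=b_j,\qquad\text{where }(\Delta x)_j:=x_{j+1}-2x_j+x_{j-1},
\end{equation}
for some $b_j\in2\pi\Z$. We call $b=(b_j)$ the \emph{code}. We will keep the code fixed and allow $k\in\C^*$ and $x_j\in\C$. The derivative along the orbit is described by the linearized equation
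\begin{equation}\label{eq:linear}
 \xi_{j+1}+\xi_{j-1}=(2+kg'(x_j))\,\xi_j .
\end{equation}

We identify $n$-periodic sequences with vectors in $\C^n$ and write $\|\cdot\|$ for the Euclidean norm, so that $\|\Delta x\|\le4\|x\|$. Define
$$
 G_k(x):=\bigl((\Delta x)_j-kg(x_j)\bigr)_{j\in\Z/n\Z},\qquad
 \Pc_b:=\{(k,p)\in\C^*\times\C^n: G_k(p)=b\}.
$$
For $(k,p)\in\Pc_b$, let $\tau$ be the trace of the linear map $(\xi_0,\xi_1)\mapsto(\xi_n,\xi_{n+1})$ defined by \eqref{eq:linear} with $x=p$. Its eigenvalues are $\lambda^{\pm1}$, where $|\lambda|\ge1$. We call $p$ a \emph{saddle} if $|\lambda|>1$, that is, if $\tau\notin[-2,2]$.

If $D$ is the degree of $g$, then $|g(z)|$ and $|g'(z)|$ are both comparable to $e^{D|\im z|}$ for large $|\im z|$. Hence
\begin{equation}\label{eq:g}
 |\im z|\le C\log(2+|g(z)|),\qquad |g'(z)|\le C(1+|g(z)|),\qquad z\in\C.
\end{equation}
Here and below the constant $C$ may change from line to line. Set $\ell(k):=1+\log^+(1/|k|)$. Since $\log(2+|g|)\le\log(2+|kg|)+\ell(k)$, for every $\varepsilon>0$ there is $C_\varepsilon$ such that
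\begin{equation}\label{eq:pointwise}
 |\im z|^2\le\varepsilon|kg(z)|^2+C_\varepsilon\,\ell(k)^2,\qquad z\in\C,\quad k\in\C^*.
\end{equation}

The map $g:\C/2\pi\Z\to\C$ is proper and has $0$ as a regular value. We can therefore fix $\delta>0$ such that every component of $\{z\in\C:|g(z)|<\delta\}$ has diameter at most $1$ and is mapped biholomorphically onto the disk $\{|w|<\delta\}$, and such that $|g'|\ge\delta$ on these components.

\begin{lemma}\label{lem:hyp}
Suppose that $|k|\ge5/\delta$ and that $|g(x_j)|<\delta$ for all $j\in\Z$. Then \eqref{eq:linear} has no nonzero bounded solution. If in addition $x$ is periodic, then $|\lambda|\ge\delta|k|-3\ge2$.
\end{lemma}

\begin{proof}
We have $|2+kg'(x_j)|\ge\delta|k|-2$. Let $\xi$ be a nonzero solution. If $|\xi_1|\ge|\xi_0|$, then by induction $|\xi_{j+1}|\ge(\delta|k|-3)|\xi_j|$ for all $j\ge1$. Otherwise the same growth occurs as $j\to-\infty$. The last assertion follows by taking a solution with $\xi_{j+n}=\lambda\xi_j$.
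\end{proof}

Our basic estimate concerns the pluriharmonic function
$$
 Q(x):=\re\sum_jx_j^2=\|x\|^2-2\|\im x\|^2 .
$$

\begin{lemma}\label{lem:Q}
There is a constant $C_0$, depending only on $g$, such that for all $n\ge1$, $k\in\C^*$ and $x\in\C^n$,
\begin{equation}\label{eq:Q}
 Q(x)\ge\tfrac12\|x\|^2-\|G_k(x)\|^2-C_0\,n\,\ell(k)^2 .
\end{equation}
In particular, all fibers of $G_k:\C^n\to\C^n$ are discrete.
\end{lemma}

\begin{proof}
By the definition of $G_k$ we have $\sum_j|kg(x_j)|^2\le32\|x\|^2+2\|G_k(x)\|^2$. Summing \eqref{eq:pointwise} with $\varepsilon=2^{-7}$ over the cycle gives
$$
 \|\im x\|^2\le\tfrac14\|x\|^2+\tfrac1{64}\|G_k(x)\|^2+C_\varepsilon\, n\,\ell(k)^2,
$$
and \eqref{eq:Q} follows. On an irreducible component $V$ of a fiber of $G_k$, the sublevel sets of $Q$ are compact by \eqref{eq:Q}. Thus $Q|_V$ attains its minimum and is constant by the maximum principle. Hence $V$ is a compact irreducible analytic subset of $\C^n$, that is, a point.
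\end{proof}

The set $\Pc_b$ is given by $n$ equations in $n+1$ variables and has discrete fibers over $\C^*$. It is therefore a curve, and $k$ is non-constant on each of its irreducible components. Let $P$ be the normalization of such a component. It is a non-compact connected Riemann surface, the map $(k,p):P\to\C^*\times\C^n$ is proper, and $\tau$ is holomorphic on $P$.

An open set $B$ is called an \emph{anti-integrable end} if $k$ maps $B$ biholomorphically onto a set $\{|k|>R\}$ with $R>0$, and $p$ is bounded on $B$.

\begin{proposition}\label{prop:end}
Let $\Omega$ be either $P$ or a connected component of $\{\tau\notin[-2,2]\}\subset P$. Then $\Omega$ contains an anti-integrable end.
\end{proposition}

\begin{proof}
We first show that $|k|/(1+\|p\|)$ is unbounded on $\Omega$. Suppose to the contrary that $|k|\le K(1+\|p\|)$ on $\Omega$, with $K\ge1$. Put $\chi=1$ in the first case of the statement and $\chi=\log|\lambda|$ in the second. Then $\chi$ is continuous on $\overline\Omega$, is positive and harmonic on $\Omega$, and vanishes on $\partial\Omega$. By \eqref{eq:orbit} and \eqref{eq:g} we have $|kg'(p_j)|\le C(1+|k|+\|p\|)$, and hence
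\begin{equation}\label{eq:chi}
 \chi\le C\log(2+|k|+\|p\|).
\end{equation}

For $t\ge2$ let
$$
 \Omega_t:=\{\beta\in\Omega: |k(\beta)|>e^{-t},\ \|p(\beta)\|<t^2\}.
$$
On $\overline{\Omega_t}$ we have $|k|\le2Kt^2$, so $\overline{\Omega_t}$ is compact. By \eqref{eq:Q} and \eqref{eq:chi} there is $C_1$, independent of $t$, such that $Q(p)\ge\frac12\|p\|^2-C_1t^2$ and $\chi\le C_1\log t$ on $\overline{\Omega_t}$. Consider the harmonic function
$$
 h_t:=\frac1t\log\frac{2Kt^2}{|k|}+\frac{2\,(Q(p)+C_1t^2)}{t^4}.
$$
Both terms are nonnegative on $\overline{\Omega_t}$. The first is at least $1$ where $|k|=e^{-t}$, and the second is at least $1$ where $\|p\|=t^2$. On the rest of $\partial\Omega_t$ we have $\chi=0$. The maximum principle gives
$$
 \chi\le C_1(\log t)\,h_t\qquad\text{on }\Omega_t .
$$
At a fixed point $\beta\in\Omega$ we have $h_t(\beta)=O(t^{-1}\log t)$. Letting $t\to\infty$ we get $\chi(\beta)\le0$, a contradiction.

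We may thus choose $\beta_0\in\Omega$, lying over a point $(k_0,p^0)\in\Pc_b$, with $|k_0|\ge K(1+\|p^0\|)$ and $K$ as large as we wish. Let $\Pi$ be the closed unit polydisk centered at $p^0$. For $z\in\Pi$ and $|\kappa|<2/|k_0|$ we have
$$
 \bigl|\kappa\bigl((\Delta z)_j-b_j\bigr)\bigr|\le C/K<\delta .
$$
In particular $|g(p_j^0)|<\delta$. Let $\psi_j$ be the inverse branch of $g$ on $\{|w|<\delta\}$ whose image contains $p_j^0$. The map
$$
 z\longmapsto\Bigl(\psi_j\bigl(\kappa((\Delta z)_j-b_j)\bigr)\Bigr)_j
$$
sends $\Pi$ into itself, and its Lipschitz constant in the maximum norm is at most $4|\kappa|/\delta<1/2$. Its fixed point $p(\kappa)$ depends holomorphically on $\kappa$, and $p(1/k_0)=p^0$.

For $\kappa\ne0$ the point $(1/\kappa,p(\kappa))$ lies in $\Pc_b$, and it is a saddle by Lemma~\ref{lem:hyp}. At a saddle, \eqref{eq:linear} has no nonzero periodic solution, so $DG_k$ is invertible and $\Pc_b$ is locally a graph over $k$. These points therefore form a connected open subset of the regular part of $\Pc_b$, which consists of saddles and contains $\beta_0$. This is the required end.
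\end{proof}

In particular, every periodic orbit is connected to the anti-integrable limit through complex parameters. A real version of this statement was conjectured for the area-preserving H\'enon family in \cite{SDM}; we make no claim about real continuation.
\medskip

{\bf Proof of part (1) of Theorem~\ref{thm:main}:} On an anti-integrable end we have $g(p_j)=O(1/|k|)$, so $\tau\to\infty$ as $k\to\infty$ by Lemma~\ref{lem:hyp}. By Proposition~\ref{prop:end}, the function $\tau$ is therefore non-constant on every $P$, and $\{\tau=2\}$ is a countable subset of $P$. If a periodic point of $F_k$ is neither hyperbolic nor irrationally elliptic, then $\tau=2$ when $n$ is a suitable multiple of its period. There are countably many choices of $n$, $b$ and $P$, so this happens for only countably many $k$.\qed
\medskip

{\bf Stability of elliptic points:} Let $Z$ be the set of numbers $2\cos2\pi\theta$ with $\theta\in\R$ not Diophantine. It has zero length. Apart from a countable set, $P$ is covered by countably many disks on which $\tau$ is a coordinate. On each of them $k$ is a holomorphic function of $\tau$, so $k(\tau^{-1}(Z))$ has zero length. Thus for almost every real $k$ all elliptic periodic points have Diophantine rotation numbers. By R\"ussmann's theorem \cite{Russmann}, an elliptic fixed point of a real-analytic area-preserving map with such a rotation number is Lyapunov stable. This proves the last assertion of Theorem~\ref{thm:main}.\qed

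\section{Complex stable manifolds}\label{sec:stable}

By a \emph{family of saddles} we mean a holomorphic map $(k,p):\Omega\to\Pc_b$ all of whose values are saddles, where $\Omega$ is a point or a non-compact connected Riemann surface. Anti-integrable ends of $\Omega$ are defined as before.

\subsection{Parametrization}
The next lemma is the classical Poincar\'e parametrization of the stable manifold, written in terms of sequences; see for example \cite{Hubbard}.

\begin{lemma}\label{lem:poincare}
For every family of saddles there are holomorphic functions $e_j$ on $\Omega\times\C$, $j\ge0$, with the following properties for each $\beta\in\Omega$.
\begin{enumerate}
\item The sequences $x_j=p_j(\beta)+e_j(\beta,s)$, $s\in\C$, are exactly the sequences $(x_j)_{j\ge0}$ that satisfy \eqref{eq:orbit} for $j\ge1$ and for which $x_j-p_j(\beta)\to0$.
\item $e_j(\beta,0)=0$ and $e_{j+n}(\beta,s)=e_j(\beta,s/\lambda(\beta))$.
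\item The map $s\mapsto(e_0(\beta,s),e_1(\beta,s))$ is an injective immersion.
\end{enumerate}
\end{lemma}

Indeed, \eqref{eq:orbit} defines an automorphism $\Phi_\beta:(x_0,x_1)\mapsto(x_n,x_{n+1})$ of $\C^2$ with the saddle fixed point $(p_0,p_1)$. Holomorphic line bundles on $\Omega$ are trivial, so there is a nowhere vanishing holomorphic stable eigenvector $\nu(\beta)$. The parametrization is the limit of $\Phi_\beta^{-m}\bigl((p_0,p_1)+\lambda^{-m}s\nu\bigr)$ as $m\to\infty$, and the convergence is locally uniform in $(\beta,s)$.

\subsection{Uniform estimates}
We call an open set $B\subset\Omega$ \emph{tame} if the functions $1/|k|$, $\|p\|$ and $1/\log|\lambda|$ are bounded on $B$, and there is a nowhere vanishing holomorphic function $\alpha$ on $B$ such that
\begin{equation}\label{eq:tame}
 |e_j(\beta,\alpha(\beta)s)|\le1\qquad\text{for }\beta\in B,\quad|s|\le1,\quad j\ge0 .
\end{equation}

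\begin{lemma}\label{lem:tame}
Consider a family of saddles over $\Omega$.
\begin{enumerate}
\item Every relatively compact open subset of $\Omega$ is tame.
\item If $B$ is an anti-integrable end, then $B\cap\{|k|>R\}$ is tame for large $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:poincare}(2) it suffices to check \eqref{eq:tame} for $0\le j<n$. Part (1) follows by taking for $\alpha$ a small constant.

For part (2) we use the coordinate $\kappa=1/k$ on $B$. The bounded function $p$ extends holomorphically to $\kappa=0$, and $g(p_j(0))=0$. By Lemma~\ref{lem:hyp} we have $|\lambda|\ge2$ for small $\kappa\ne0$, so it remains to find $\alpha$.

Let $Y$ be the Banach space of sequences $y=(y_j)_{j\ge1}$ with norm $\sup_j2^j|y_j|$. For $(\kappa,t,y)$ near the origin of $\C^2\times Y$ put $y_0=t$ and
$$
 \Psi(\kappa,t,y):=\bigl(g(p_j(\kappa)+y_j)-g(p_j(\kappa))-\kappa(\Delta y)_j\bigr)_{j\ge1}\in Y.
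$$
This map is holomorphic and $\Psi(\kappa,0,0)=0$. Its derivative with respect to $y$ at the origin is multiplication by the periodic sequence of nonzero numbers $g'(p_j(0))$, which is invertible. By the implicit function theorem there are $r\in(0,1)$ and a holomorphic solution $y(\kappa,t)$ of $\Psi=0$ on $\{|\kappa|,|t|<r\}$, with $y(\kappa,0)=0$ and $|y_j(\kappa,t)|\le2^{-j}$ for all $j\ge0$.

Fix $\beta\in B$ with $|\kappa|<r$. The sequence $p_j+y_j(\kappa,t)$ satisfies \eqref{eq:orbit} for $j\ge1$. By Lemma~\ref{lem:poincare} there is a unique $s(t)$ with
$$
 y_j(\kappa,t)=e_j(\beta,s(t))\qquad\text{for all }j\ge0 .
$$
The function $s(t)$ is holomorphic, because these orbits lie in the local stable manifold after a number of steps that does not depend on $t$. We have $s(0)=0$ and $e_0(\beta,s(t))=t$. Hence $s(t)$ is univalent on $\{|t|<r\}$, and
$$
 a(\beta):=s'(0)=1/\partial_se_0(\beta,0)
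$$
is a nowhere vanishing holomorphic function of $\beta$. By the Koebe quarter theorem the image of $s(t)$ contains the disk $\{|s|<r|a(\beta)|/4\}$, and on this disk $|e_j|\le1$ for all $j\ge0$. Thus $\alpha=ra/5$ satisfies \eqref{eq:tame}.
\end{proof}

\section{Exclusion of persistent homoclinic tangencies}\label{sec:homoclinic}

Equation \eqref{eq:orbit} keeps its form under $j\mapsto-j$, so the two tails of an orbit can be treated in the same way. Fix two families of saddles $(k,p^+)$ and $(k,p^-)$ over the same $\Omega$, with the same function $k$, a common period $n$, and codes $b^+$ and $b^-$. Let $\lambda_\pm$ and $e_j^\pm$ be as in Section~\ref{sec:stable}. In this section tame sets and anti-integrable ends are understood to be such for both families. We also fix $N\ge1$ and a code $b=(b_j)_{j\in\Z}$ with
\begin{equation}\label{eq:code}
 b_{N+j}=b_j^+,\qquad b_{-N-j}=b^-_j\qquad(j\ge1).
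\end{equation}

Let $x^+(\beta,s)$ and $x^-(\beta,u)$ be the solutions of \eqref{eq:orbit} on $\Z$ determined by
$$
 x^+_{N+j}=p^+_j+e_j^+(\beta,s),\qquad x^-_{-N-j}=p^-_j+e_j^-(\beta,u)\qquad(j\ge0).
$$
Their entries are holomorphic. The connecting orbits with code $b$ form the analytic set
$$
 \Hc:=\{(\beta,s,u)\in\Omega\times\C^2: x_0^+=x_0^-,\ x_1^+=x_1^-\}.
$$
On $\Hc$ the two solutions coincide, and we denote them by $x$. Let $\pi:\Hc\to\Omega$ be the projection.

The sequences $\partial_sx^+$ and $\partial_ux^-$ are nonzero solutions of \eqref{eq:linear} which tend to zero as $j\to+\infty$ and $j\to-\infty$, respectively. Their Wronskian
$$
 \omega:=\partial_sx_0^+\,\partial_ux_1^--\partial_sx_1^+\,\partial_ux_0^-
$$
is holomorphic on $\Hc$. Since the Wronskian of two solutions does not depend on $j$, any two solutions that tend to zero in the same direction are proportional. Therefore $\omega=0$ if and only if \eqref{eq:linear} has a nonzero solution tending to zero in both directions, that is, if and only if $x$ is an orbit of tangency.

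The sum defining $Q(x)$ now diverges, so we subtract the periodic tails. Define $v\in\ell^2(\Z)$ by
$$
 v_{N+j}=e^+_j(\beta,s),\quad v_{-N-j}=e_j^-(\beta,u)\quad(j\ge0),\qquad v_j=x_j^+\quad(|j|<N).
$$
By Lemma~\ref{lem:poincare}(2) the series $Q(v)=\re\sum_jv_j^2$ converges locally uniformly, so $Q(v)$ is pluriharmonic on $\Omega\times\C^2$. The next lemma is the counterpart of Lemma~\ref{lem:Q}. The period is replaced by the time that the orbit spends away from the two saddles, and this time is not bounded on $\Hc$.

\begin{lemma}\label{lem:U}
Let $S$ be an irreducible component of $\Hc$ and let $B\subset\Omega$ be tame. Rescale $s$ and $u$ over $B$ so that \eqref{eq:tame} holds with $\alpha=1$ for both families. Then there is a function $U:B\times\C^2\to\R\cup\{+\infty\}$ such that $-U$ is plurisubharmonic, $U$ is finite on a dense subset of $S\cap\pi^{-1}(B)$, and
\begin{equation}\label{eq:U}
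 U\ge\tfrac14\|v\|^2+\log^+|s|+\log^+|u|\qquad\text{on }S\cap\pi^{-1}(B).
\end{equation}
\end{lemma}

\begin{proof}
All constants in this proof are uniform on $\pi^{-1}(B)$. Put $M:=1+\log^+|s|+\log^+|u|$, and let $m\ge0$ be the least integer with $|s|\le|\lambda_+|^m$ and $|u|\le|\lambda_-|^m$. Since $B$ is tame, $m\le CM$. By Lemma~\ref{lem:poincare}(2), \eqref{eq:tame} and the Schwarz lemma,
$$
 |e^\pm_{(m+l)n+i}|\le|\lambda_\pm|^{-l},\qquad l\ge0,\quad0\le i<n .
$$
Hence the set $J=\{j:|j|<N+mn\}$ has at most $CM$ elements, and $\sum_{j\notin J}|v_j|^2\le C$.

The sequences $x-v$ and $b$ are bounded, so \eqref{eq:orbit} gives $|kg(x_j)|\le|(\Delta v)_j|+C$. Using \eqref{eq:pointwise} with $\varepsilon=2^{-8}$ we obtain
$$
 |\im v_j|^2\le2|\im x_j|^2+C\le2^{-7}|kg(x_j)|^2+C\le2^{-6}|(\Delta v)_j|^2+C .
$$
Summing over $j\in J$ and adding the tails yields $\|\im v\|^2\le\frac14\|v\|^2+CM$. Thus there is $C_2>0$ with
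\begin{equation}\label{eq:Qv}
 Q(v)\ge\tfrac12\|v\|^2-C_2M .
\end{equation}

It remains to compensate for the term $C_2M$. By Lemma~\ref{lem:poincare}, the holomorphic functions $e_0^+/s$ and $e_1^+/s$ have no common zero. Before rescaling they are defined on all of $\Omega\times\C$, and $S$ is irreducible, so one of them vanishes only on a nowhere dense subset of $S$. Rescaling does not change its zeros over $B$. Call this function $\sigma^+$. We claim that
$$
 \log^+|s|\le-\log|\sigma^+|+\log^+\|v\| .
$$
For $|s|\le1$ this holds because $|\sigma^+|\le1$ by the Schwarz lemma, and for $|s|>1$ it holds because $|s\sigma^+|\le\|v\|$. Choosing $\sigma^-$ in the same way, we get
\begin{equation}\label{eq:sigma}
 -\log|\sigma^+\sigma^-|\ge M-1-2\log^+\|v\| .
\end{equation}
Now set
$$
 U:=Q(v)-(C_2+1)\log|\sigma^+\sigma^-|+C_3 .
$$
By \eqref{eq:Qv} and \eqref{eq:sigma},
$$
 U\ge\tfrac12\|v\|^2+M-(C_2+1)(1+2\log^+\|v\|)+C_3,
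$$
which implies \eqref{eq:U} if $C_3$ is large enough.
\end{proof}

\begin{lemma}\label{lem:fibers}
The fibers of $\pi$ are discrete.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is a point. Let $S$ be an irreducible component of $\Hc$. The function $U$ is lower semicontinuous, and by \eqref{eq:U} its sublevel sets in $S$ are compact. So $U|_S$ attains a finite minimum and is constant by the maximum principle. Hence $S$ is compact, and it is a point.
\end{proof}

From now on let $\Omega$ be a Riemann surface. Since $\Hc$ is defined by two equations in a threefold, Lemma~\ref{lem:fibers} shows that it is a curve and that $\pi$ is non-constant on each irreducible component. Let $S$ denote the normalization of a component. It is a non-compact connected Riemann surface, and we write $\pi:S\to\Omega$ for the induced open map. The following lemma is of Phragm\'en--Lindel\"of type.

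\begin{lemma}\label{lem:puncture}
Let $B\subset\Omega$ be a tame set that meets $\pi(S)$, and let $\zeta:B\to\D^*$ be a biholomorphism onto the punctured unit disk. Then there is a constant $C$ such that, for every small $\rho>0$, some point of $S$ lying over $B$ satisfies
$$
 |\zeta\circ\pi|=\rho\qquad\text{and}\qquad\|v\|^2\le C\log(1/\rho).
$$
\end{lemma}

\begin{proof}
We write $\zeta$ for $\zeta\circ\pi$. Choose $a\in\pi^{-1}(B)\subset S$ with $U(a)<\infty$, and choose $r$ with $|\zeta(a)|<r<1$. For a sufficiently small $\eta>0$, the subharmonic function
$$
 h:=\log\frac r{|\zeta|}-\eta U
$$
is positive at $a$. Let $0<\rho<|\zeta(a)|$ and $X=\{\rho\le|\zeta|\le r\}\subset S$. On $X\cap\{h\ge0\}$ the function $U$ is bounded, so this set is compact by \eqref{eq:U}. Hence $h$ attains a positive maximum on $X$.

We claim that the maximum is attained at a point where $|\zeta|=\rho$. It is not attained where $|\zeta|=r$, since there $h\le0$. If it is attained at a point of $\{\rho<|\zeta|<r\}$, then $h$ is constant on the component of this open set that contains the point. That component is then relatively compact, so it has a boundary point in $S$. By upper semicontinuity the maximum is attained at this boundary point too, which proves the claim.

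At a point with $|\zeta|=\rho$ and $h>0$ we have $\frac14\|v\|^2\le U\le\eta^{-1}\log(1/\rho)$.
\end{proof}

\begin{proposition}\label{prop:transverse}
If $\Omega$ contains an anti-integrable end, then $\omega$ has at most countably many zeros on $\Hc$.
\end{proposition}

\begin{proof}
The curve $\Hc$ has countably many irreducible components, so it suffices to show that $\omega\not\equiv0$ on each $S$.

We first prove that $\pi(S)$ is dense in $\Omega$. Let $B'$ be a relatively compact coordinate disk around a point of $\overline{\pi(S)}$, and let $\beta\in B'$. The set $B'\setminus\{\beta\}$ is biholomorphic to $\D^*$, is tame by Lemma~\ref{lem:tame}(1), and meets the open set $\pi(S)$. Lemma~\ref{lem:puncture} shows that $\beta\in\overline{\pi(S)}$. Thus $\overline{\pi(S)}$ is both open and closed, and it equals $\Omega$.

By Lemma~\ref{lem:tame}(2) there is a tame anti-integrable end $B\simeq\{|k|>R\}$, and by density it meets $\pi(S)$. Lemma~\ref{lem:puncture} with $\zeta=R/k$ gives a sequence of points of $S$ along which $k\to\infty$ and
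$$
 \sup_j|x_j|\le C+\|v\|=O\bigl(\sqrt{\log|k|}\bigr).
$$
By \eqref{eq:orbit}, $\sup_j|g(x_j)|\to0$ along this sequence. Far enough in the sequence Lemma~\ref{lem:hyp} applies, so \eqref{eq:linear} has no nonzero bounded solution and $\omega\neq0$.
\end{proof}

{\bf Proof of part (2) of Theorem~\ref{thm:main}:} Suppose that $k_0\ne0$ and that $F_{k_0}$ has a hyperbolic periodic orbit $O$ of period $n$ such that $W^s(O)$ and $W^u(O)$ are tangent at some point. Lift $O$ to $p^0\in\R^n$, with code $b^+$. Then $(k_0,p^0)$ is a regular point of $\Pc_{b^+}$. It belongs to a connected component $\Omega$ of $\{\tau\notin[-2,2]\}$ in one of the surfaces $P$.

After a shift of time, the orbit of tangency has a lift $(x_j)$ such that $x_j-p^0_j\to0$ as $j\to+\infty$ and $x_j-p^0_{j+r}\to0$ as $j\to-\infty$, for some $r\in\Z$. Consider the two families of saddles over $\Omega$ given by
$$
 p_j^+=p_j,\qquad p_j^-=p_{r-j}.
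$$
The second one consists of saddles because shifting and reversing time does not change $\tau$. The code $b$ of $(x_j)$ takes values in the discrete set $2\pi\Z$, so it satisfies \eqref{eq:code} when $N$ is a large multiple of $n$. Thus the tangency gives a zero of $\omega$ on $\Hc$ at which $k=k_0$.

By Proposition~\ref{prop:end}, $\Omega$ contains an anti-integrable end for $p^+$, and hence also for $p^-$. By Proposition~\ref{prop:transverse}, $k_0$ belongs to a countable set determined by the data $(n,b^+,\Omega,r,N,b)$. There are only countably many such data.\qed
\medskip

{\bf Proof of part (3) of Theorem~\ref{thm:main}:} Fix a real $k\ne0$ and two hyperbolic periodic orbits $O$ and $O'$, possibly equal. As above, every orbit in $W^u(O)\cap W^s(O')$ is represented by a point of one of countably many sets $\Hc$, now with $\Omega$ a single point. These sets are discrete by Lemma~\ref{lem:fibers}. Hence $W^u(O)\cap W^s(O')$ is countable, and $F_k$ has no connections. (For entire diffeomorphisms of the plane the absence of connections is due to Ushiki \cite{Ushiki}.)

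Let $E$ consist of $0$ and the countably many parameters excluded in parts (1) and (2). For $k\notin E$ the hypotheses of Theorem~\ref{thm:oc} are satisfied, and the homoclinic points it provides are transverse by part (2).\qed

\begin{remark}\label{rem:hetero}
Proposition~\ref{prop:transverse} also excludes a persistent tangency between two different periodic orbits, provided that they can be continued together, both remaining saddles, to an anti-integrable end. The proof of Proposition~\ref{prop:end} does not give such a continuation in general, because $\min\{\log|\lambda_+|,\log|\lambda_-|\}$ need not be subharmonic.
\end{remark}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

Fix a real $k\neq0$ and write $G=G_k:\C^n\to\C^n$. In this section all constants may depend on $k$ and $g$, but not on $n$. Define
$$
 \varphi(x):=\max\{\pi^2n+1-Q(x),\,0\},\qquad
 \Nc(c):=\sum_{G(x)=c}\varphi(x),\quad c\in\C^n,
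$$
where the points of the discrete set $G^{-1}(c)$ are counted with multiplicity. The function $\varphi$ is continuous and plurisubharmonic, and $\varphi\ge1$ on $[-\pi,\pi]^n$.

\begin{lemma}\label{lem:psh}
The function $\Nc$ is finite, continuous and plurisubharmonic on $\C^n$.
\end{lemma}

\begin{proof}
The function $\varphi$ vanishes outside the closed set $X=\{Q\le\pi^2n+1\}$, and $G|_X$ is proper by \eqref{eq:Q}. Given $c_0$, the set $G^{-1}(c_0)\cap X$ is therefore finite. Choose open balls $B_1,\dots,B_r$ around its points, whose closures are disjoint and contain no other points of $G^{-1}(c_0)$. A sufficiently small ball $V$ around $c_0$ is disjoint from the closed sets $G(\partial B_i)$ and $G(X\setminus\bigcup_iB_i)$.

Each map $G:B_i\cap G^{-1}(V)\to V$ is then proper, hence a finite branched covering, and $\Nc|_V$ is the sum of the push-forwards of $\varphi$ under these coverings. Such a push-forward is continuous. Outside the critical values it is locally a finite sum of compositions of $\varphi$ with holomorphic maps, so it is plurisubharmonic there. The critical values lie in a proper analytic subset of $V$, and hence the push-forward is plurisubharmonic on all of $V$.
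\end{proof}

Every point of $\Fix(F_k^n)$ is determined by the lift $p\in[-\pi,\pi)^n$ of its orbit. The code $b=G(p)\in(2\pi\Z)^n$ satisfies $|b_j|\le4\pi+|k|\max_\R|g|$, so at most $C^n$ codes occur. The number of lifts with code $b$ is at most $\Nc(b)$. It therefore suffices to prove that $\Nc(b)\le C^n$ for each of these codes.

Let $\Pi$ be the unit polydisk centered at $b$, and let $dV$ be the Lebesgue measure on $\C^n$. By Lemma~\ref{lem:psh}, the sub-mean value inequality and a change of variables,
\begin{equation}\label{eq:mean}
 \Nc(b)\le\frac1{\pi^n}\int_\Pi\Nc\,dV=\frac1{\pi^n}\int_{G^{-1}(\Pi)}\varphi\,|\det DG|^2\,dV .
\end{equation}
Suppose that $x\in G^{-1}(\Pi)$ and $\varphi(x)>0$. Then $\|G(x)\|^2\le Cn$ and $Q(x)\le Cn$, so \eqref{eq:Q} gives
$$
 \|x\|^2\le C_4n .
$$
It follows that $\varphi(x)\le Cn$ and that $\sum_j|x_j|\le\sqrt{C_4}\,n$. The $j$th row of $DG(x)$ has norm at most $4+|kg'(x_j)|\le Ce^{D|x_j|}$, so Hadamard's inequality gives
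$$
 |\det DG(x)|\le C^n\exp\Bigl(D\sum_j|x_j|\Bigr)\le\bigl(Ce^{D\sqrt{C_4}}\bigr)^n .
$$
Finally, the ball $\{\|x\|^2\le C_4n\}$ in $\C^n$ has volume $(\pi C_4n)^n/n!\le(e\pi C_4)^n$. Inserting these three bounds in \eqref{eq:mean} yields $\Nc(b)\le C^n$, which proves the theorem.\qed

\begin{remark}
This proof uses only the first inequality in \eqref{eq:g} and the bound $|g'(z)|\le Ce^{D|z|}$. In particular the zeros of $g$ need not be simple. The proof also applies, with $\C^n$ replaced by $(\C^d)^n$, to the map \eqref{eq:standard} on $\T^{2d}$ whenever $g:\R^d\to\R^d$ is a trigonometric polynomial map satisfying $|\im z|\le C\log(2+|g(z)|)$ on $\C^d$.
\end{remark}

\end{document}
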